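\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{iconj}{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\Lambda}
\newcommand{\Zur}{\mathbb{Z}_p^{\mathrm{ur}}}
\newcommand{\Lur}{\Lambda^{\mathrm{ur}}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
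\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\kk}{\mathtt{k}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Kolyvagin's conjecture at split primes of arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
W.~Zhang proved many cases of Kolyvagin's conjecture on derived Heegner classes at good ordinary primes, and later work has reached further primes of good or multiplicative reduction. We prove the conjecture with no condition on the reduction type: it holds for every elliptic curve $E/\QQ$, every prime $p\geq5$ with $E[p]$ irreducible, and every imaginary quadratic field in which $2$, $p$ and the bad primes of $E$ split. We also prove the anticyclotomic main conjecture in the same generality. The main tool is a Pfaffian formula for the Kolyvagin derivatives of the anticyclotomic $p$-adic $L$-function, which takes the place of a $\LL$-adic Euler system. The lower bound for the Selmer group is imported modulo $p$ from a theorem of Fouquet and Wan, applied to an auxiliary modular form.
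\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $p\geq 5$ is a prime. Kolyvagin attached a system of Galois cohomology classes to the Heegner points on an elliptic curve. He showed in \cite{Kol} that this system governs the $p^\infty$-Selmer group in any rank, provided that it is not identically zero, and he conjectured that it never is. The known proofs in higher rank depend on the reduction type of the curve at $p$.

This article removes that dependence when $p$ splits in the Heegner field, as it must if $p$ is a prime of bad reduction. We prove Kolyvagin's conjecture (Theorem~A) and the anticyclotomic main conjecture (Theorem~B) for all reduction types at once, including additive potentially supersingular reduction. Both rest on an upper bound for the Selmer group (Theorem~C) whose proof uses no norm-compatible family of Heegner classes.

We first recall the conjecture and what is known about it.

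\subsection{Derived Heegner classes}
Let $E/\QQ$ be an elliptic curve of conductor $N$, with newform $f_E=\sum a_mq^m$ and Tate module $T=T_pE$. Fix a parametrization $\pi_E:X_0(N)\to E$ sending $\infty$ to $0$. Let $K$ be an imaginary quadratic field of discriminant $D_K<-4$ in which the primes dividing $N$ split, and fix an ideal $\mathfrak N$ with $\oo_K/\mathfrak N\cong\ZZ/N$. Write $\oo_n$ for the order of conductor $n$ and $K[n]$ for its ring class field. For $n$ prime to $N$, the curve $\mathbb C/\oo_n$ with its $(\mathfrak N\cap\oo_n)$-torsion defines a point $x_n\in X_0(N)(K[n])$. Put $y_n=\pi_E(x_n)$.

A \emph{Kolyvagin prime} is a prime $\ell\nmid Np$, inert in $K$, for which
$$M(\ell):=\min\{\ord_p(\ell+1),\ord_p(a_\ell)\}>0.$$
For a square-free product $n$ of such primes, put $M(n)=\min_{\ell\mid n}M(\ell)$, with the conventions $M(1)=\infty$ and $p^\infty=0$. Kolyvagin's derivative construction, recalled in Section~\ref{sec:derivatives}, turns $y_n$ into a class $\kappa_n\in H^1(K,T/p^{M(n)}T)$.

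\begin{iconj}[Kolyvagin]
There is an $n$ such that $\kappa_n\neq0$.
\end{iconj}

W.~Zhang \cite{Zha} proved this at good ordinary primes under surjectivity and ramification hypotheses on $E[p]$. Skinner and Zhang \cite{SZ} treated certain multiplicative primes, and Sweeting \cite{Swe} relaxed the hypotheses at good primes. Burungale, Castella, Grossi and Skinner \cite{BCGS} deduced the conjecture at good ordinary split primes from the anticyclotomic main conjecture. Their approach has been extended to further good primes by Castella and Sano \cite{CS}, Lei and Zhao \cite{LZ}, and Kim \cite{Kim}.

At additive primes, the $p$-converse theorem announced in \cite{OA} (see also \cite{BT}) gives $\kappa_1\neq0$ when the Selmer group over $K$ has corank one. In larger corank $\kappa_1$ is torsion, and that theorem does not apply.

\subsection{The results}
\subsubsection{The setup}
We use the following hypotheses.

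\smallskip
\noindent(\textbf{H.irr}) The $G_\QQ$-module $E[p]$ is irreducible.

\noindent(\textbf{H.Heeg}) Every prime dividing $Np$ splits in $K$, and $D_K\neq-3$ is odd.

\noindent(\textbf{H.2}) The prime $2$ splits in $K$.
\smallskip

\noindent The first two are in force throughout the article. The last two together say exactly that the primes dividing $2Np$ split in $K$. Write $p=v\bar v$ in $K$, with $\bar v\nmid\mathfrak N$.

\subsubsection{Kolyvagin's conjecture}
\begin{thma}[Theorem~\ref{thm:final} below]
Assume \textup{(\textbf{H.irr})}, \textup{(\textbf{H.Heeg})} and \textup{(\textbf{H.2})}. Then Kolyvagin's conjecture holds. More precisely, some $\kappa_n$ has non-zero localization at $v$.
\end{thma}

Nothing is assumed about the reduction of $E$ at $p$ or elsewhere, its Tamagawa numbers, or the class number of $K$. The curve may have complex multiplication.

\begin{rem}
Suppose that $G_\QQ\to\mathrm{Aut}(E[p])$ is surjective. Let $r^{\pm}$ be the coranks of the $p^\infty$-Selmer groups over $\QQ$ of $E$ and of its twist by $K$. By Theorem~A and \cite[Theorem~4]{Kol}, the least number of prime factors of an $n$ with $\kappa_n\ne0$ is $\max(r^+,r^-)-1$.
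\end{rem}

\subsubsection{The anticyclotomic main conjecture}
Let $K_\infty/K$ be the anticyclotomic $\ZZ_p$-extension and $\Gamma$ its Galois group. Put $\Zur=W(\overline{\FF}_p)$, $\LL=\ZZ_p[[\Gamma]]$ and $\Lur=\Zur[[\Gamma]]$. Let $X$ be the dual of the Selmer group of $E$ over $K_\infty$ that is relaxed at $v$ and strict at $\bar v$ (Definition~\ref{def:X}). Let $\cL\in\Lur$ be the square-root $p$-adic $L$-function of \cite{BDP,Bra}, which we construct for any reduction type in Definition~\ref{def:delta}.

\begin{thmb}[Theorem~\ref{thm:final} below]
Under the hypotheses of Theorem~A, the $\LL$-module $X$ is torsion with $\mu(X)=0$, and
$$\ch_\LL(X)\,\Lur=(\cL^2).$$
\end{thmb}

\begin{rem}
At good ordinary primes this equality is proved in \cite{BCS}, integrally so when the residual representation is surjective. For multiplicative primes see \cite{Cas}. At additive potentially ordinary primes, Lei and Neamti \cite{LN} have recently proved one divisibility in the anticyclotomic main conjectures.
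\end{rem}

\subsubsection{Kolyvagin derivatives of the $p$-adic $L$-function}
When $E$ has additive reduction at $p$ we have $a_p=0$, so the Heegner points of large $p$-power conductor have trace zero. The usual $\LL$-adic Kolyvagin system is therefore not available. The function $\cL$ nevertheless has Kolyvagin derivatives $\delta_\nn\in\LL$, indexed by finite sets $\nn$ of limits of Kolyvagin primes, and $\delta_\emptyset$ is a unit multiple of $\cL$. Our main technical result (Theorem~\ref{thm:main}) is the identity
$$\delta_\nn=\Pf(\omega_\nn)\cdot\delta_\emptyset,$$
where $\omega_\nn$ is an alternating form over the fraction field of $\LL$, defined by Galois cohomology alone. At a given height one prime, a suitable $\nn$ makes $\Pf(\omega_\nn)^{-2}$ a generator of the characteristic ideal of $X$. Since $\delta_\nn$ is integral, we obtain the following.

\begin{thmc}[Theorem~\ref{thm:upper} below]
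Assume \textup{(\textbf{H.irr})} and \textup{(\textbf{H.Heeg})}. Then $X$ is torsion and $\ch_\LL(X)$ divides $\cL^2$. If the two vanish to the same order at the trivial character, then the conclusion of Theorem~A holds.
\end{thmc}

It then remains to compare $\lambda$-invariants. This is a question modulo $p$, so we may replace $f_E$ by any congruent form. We choose one of level prime to $p$ that is new at a prime inert in $K$. For such a form, the Eisenstein congruence theorem of Fouquet and Wan gives a lower bound in two variables. Its $p$-adic $L$-function vanishes identically on the anticyclotomic line, so we reduce modulo $p$ and remove an Euler factor before restricting to that line.

\begin{rem}
The theorem of Fouquet and Wan is stated as Theorem~\ref{thm:FW}. We quote it from the preprint \cite{FW}; the weight two, square-free level case is the subject of \cite{CLW}. Theorems~A and~B depend on it, and it is the only reason for (\textbf{H.2}). Theorem~C does not depend on it. We do not treat $p\le3$, reducible $E[p]$, or good primes $p$ that do not split in $K$.
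\end{rem}

\begin{rem}
Core vertices are due to Mazur and Rubin \cite{MR}, and Howard \cite{How} adapted their method to Heegner points. We also use the principle of \cite{Buy} that auxiliary primes chosen for a residual representation control all of its Artinian deformations. Limits of primes along an ultrafilter are taken from Sweeting \cite{Swe}. The comparison of Iwasawa invariants follows Greenberg and Vatsal \cite{GV}, and congruences between anticyclotomic $p$-adic $L$-functions were studied in \cite{KL,LMX}.
\end{rem}

\subsection{Notations}
Fix embeddings of $\overline\QQ$ into $\mathbb C$ and $\mathbb C_p$, the latter inducing $v$. Let $\tau\in G_\QQ$ be complex conjugation. Let $N'$ be the prime-to-$p$ part of $N$, and $\Sigma$ the set of primes of $K$ dividing $Np$. Write $G_{K,n}$ for the Galois group of the maximal extension of $K$ unramified outside $Npn$. Frobenius elements are arithmetic. The Pontryagin and Cartier duals of a module $M$ are $M^\vee$ and $M^*=M^\vee(1)$.

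Let $\rho$ denote the Galois action on $T$, and put $V=T\otimes\QQ_p$. A fixed generator $(\zeta_{p^a})_a$ of $\ZZ_p(1)$ turns the Weil pairing into a form $\langle\,,\rangle:T\times T\to\ZZ_p$. Since $\det\rho(\tau)=-1$, the form
$$b(x,y)=\langle x,\tau y\rangle$$
is perfect and symmetric, and the two eigenlines of $\tau$ are isotropic for it.

Let $K_i$ be the $i$-th layer of $K_\infty$ and $\gamma$ a topological generator of $\Gamma$. Let $\mm$ be the maximal ideal and $Q$ the fraction field of $\LL$. Write $[g]$ for the image of $g\in G_K$ in $\Gamma$. For a $\LL$-algebra $B$, let $T_B$ be $T\otimes B$ with $g$ acting by $\rho(g)\otimes[g]^{-1}$, and put $\TT=T_\LL$. We extend $\langle\,,\rangle$, $b$ and $\tau$ to $T_B$ by $B$-linearity. For a character $\chi$ of $\Gamma$ of finite order, put $\oo_\chi=\LL/\ker\chi$, $T_\chi=T_{\oo_\chi}$ and $V_\chi=T_\chi[1/p]$. The trivial character is $\mathbf 1$.

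\section{Local conditions and Selmer groups}
\label{sec:selmer}
\subsection{The Galois representation}
\begin{lemma}\label{lem:image}\
\begin{itemize}
\item[(i)] $E[p]$ is absolutely irreducible over $K$, and $\Gal(K_\infty(E[p^\infty])/K)=\rho(G_\QQ)\times\Gamma$.
\item[(ii)] The first cohomology of this group with values in $T_B$ vanishes for every finite quotient ring $B$ of $\LL$.
\item[(iii)] Let $w\in\{v,\bar v\}$. Then $H^0(K_w,\TT/\fP\TT)=0$ for every height one prime $\fP$ of $\LL$, and $H^0(K_w,\TT^*)$ is finite.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The field $K$ ramifies at a prime not dividing $Np$, so it is not contained in $\QQ(E[p^\infty])$. Thus $\rho(G_K)=\rho(G_\QQ)$, and an odd irreducible representation is absolutely irreducible. Moreover, $\Gal(K(E[p^\infty])/\QQ)$ has a central element that is non-trivial on $K$. It acts both trivially and by inversion on the Galois group of $K_\infty\cap K(E[p^\infty])$ over $K$, so that group is trivial.

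(ii) The image of $\rho$ modulo $p$ contains a non-trivial scalar. Otherwise, by Dickson's classification, it would be isomorphic to a dihedral group, $A_4$, $S_4$ or $A_5$, and none of these surjects onto $\FF_p^\times$. Taking a limit of $p$-power powers, we find a non-trivial scalar of order prime to $p$ in $\rho(G_\QQ)$. Now apply Sah's lemma.

(iii) If $\fP=(p)$, use an element of $G_{K_w}$ that is trivial on $E[p]$ and non-trivial in $\Gamma$. For other $\fP$, a non-zero invariant gives a character $\eta$ of $G_{K_w}=G_{\QQ_p}$ that factors through $\Gamma$ and is a subrepresentation of $V\otimes\overline\QQ_p$. In particular $\eta$ is de Rham.

Let $\alpha\in K$ generate a positive power of $w$, and put $x=\alpha/\bar\alpha\in K_w^\times$. Since $\Gamma$ is anticyclotomic, global reciprocity gives $\eta(x)=1$. The value at $x$ of the Weil--Deligne character of $\eta$ is therefore an integral power of $x$, and so has complex absolute value $1$. But $x$ has non-zero valuation, and the kernel of monodromy in the Weil--Deligne representation of $V$ has weight $-1$ or $-2$. This is a contradiction.

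Finally, $H^0(K_w,\TT^*)$ is dual to the $G_{K_w}$-coinvariants of $\TT(-1)$. If these were supported at $\fP$, the Weil pairing would contradict what we have just proved for the image of $\fP$ under $\gamma\mapsto\gamma^{-1}$.
\end{proof}

By (i), no finite subquotient of $\TT$ or $\TT^*$ has non-zero $G_K$-invariants. Hence $H^1(G_{K,n},-)$ is left exact on such modules and their direct sums. In particular $H^1(G_{K,n},M)[\mm]=H^1(G_{K,n},M[\mm])$.

\begin{define}\label{def:X}
For a discrete $G_{K,1}$-module $M$, put
$$\Sel(M)=\ker\Big(H^1(G_{K,1},M)\lra\prod_{w\in\Sigma,\ w\ne v}H^1(K_w,M)\Big).$$
Let $X=\Sel(\TT^*)^\vee$. It is a finitely generated $\LL$-module.
\end{define}

\subsection{Limits of Kolyvagin primes}
A \emph{framing} of a prime $\ell\nmid Np$ inert in $K$ consists of a decomposition group at $\ell$ in $G_\QQ$, a Frobenius element $\Fr_\ell$ in it, and an element $\sigma_\ell$ of its inertia group. We require that $\sigma_\ell$ generate the tame quotient and multiply $\ell^{1/p^a}$ by $\zeta_{p^a}$ for every $a$. Put $\phi_\ell=\Fr_\ell^2\in G_K$. Ring class fields are generalized dihedral over $\QQ$, so $\phi_\ell$ acts trivially on all of them.

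Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. The phrase ``almost all $i$'' refers to $\mathcal U$.

\begin{define}
An \emph{ultraprime} is a sequence $\fl=(\ell_i)$ of framed primes such that $\Fr_{\ell_i}$ and $\tau$ agree on $K_i(E[p^i])$. In particular $M(\ell_i)\geq i$. A \emph{vertex} is a finite set $\nn$ of ultraprimes whose $i$-th terms are distinct for each $i$. We write $n_i$ for the product of these terms. For a quotient ring $B$ of $\LL$, put
$$\HH_\nn(B)=\varprojlim_m\ \prod\nolimits_{\mathcal U}H^1(G_{K,n_i},T_{B/\mm^mB}).$$
\end{define}

For fixed $m$ and large $i$, the decomposition group at $\ell_i$ in $G_K$ acts trivially on $T_{B/\mm^mB}$. Classes may then be evaluated at $\sigma_{\ell_i}$ and $\phi_{\ell_i}$, and a class is unramified at $\ell_i$ exactly when it vanishes at $\sigma_{\ell_i}$. It follows that the groups in the ultraproduct have bounded order, so the ultraproduct is finite. In the limit we obtain $B$-linear maps
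$$\sing_\fl,\ \fin_\fl:\HH_\nn(B)\to T_B,\qquad \loc_w:\HH_\nn(B)\to H^1(K_w,T_B)\quad(w\in\Sigma),$$
where $\sing_\fl$ is evaluation at $(\sigma_{\ell_i})$ and $\fin_\fl$ is evaluation at $(\phi_{\ell_i})$. We write $\sing$ and $\fin$ for the maps to $T_B^\nn=\bigoplus_{\fl\in\nn}T_B$ with these components, and we extend $b$ to $T_B^\nn$ as an orthogonal sum.

Let $H_0$ be the absolute Galois group of $K_\infty(E[p^\infty])$, and let $H$ be the group of sequences $h=(h_i)$ in $H_0$. Then $G_\QQ$ acts on $H$ by conjugation, and evaluation gives a map $\HH_\nn(B)\to\Hom_{G_K}(H,T_B)$.

\begin{lemma}\label{lem:basic}\
\begin{itemize}
\item[(i)] $\HH_\emptyset(B)=H^1(G_{K,1},T_B)$. For $\nn'\subset\nn$, the module $\HH_{\nn'}(B)$ is the common kernel on $\HH_\nn(B)$ of the $\sing_\fl$ with $\fl\in\nn\setminus\nn'$. In particular $\HH_\nn(B)$ is finitely generated.
\item[(ii)] For $0\neq\xi\in\mm$, the sequence $0\to\HH_\nn(\LL)\xrightarrow{\xi}\HH_\nn(\LL)\to\HH_\nn(\LL/\xi)$ is exact.
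\item[(iii)] The map $\HH_\nn(B)\to\Hom_{G_K}(H,T_B)$ is injective.
\end{itemize}
\end{lemma}
\begin{proof}
Ultraproducts and inverse limits of finite groups are exact. This gives (i). For (ii), apply the left exactness of $H^1$ to the sequences
$$0\lra\LL/(\mm^m:\xi)\xrightarrow{\ \xi\ }\LL/\mm^m\lra\LL/(\xi,\mm^m)\lra0$$
tensored with $\TT$. The ideals $(\mm^m:\xi)$ are cofinal with the powers of $\mm$ by the Artin--Rees lemma. Part (iii) follows from Lemma~\ref{lem:image}(ii) and inflation-restriction.
\end{proof}

For a cocycle $z$, put $z^\tau(g)=\tau z(\tau g\tau)$. This is a cocycle for the action $\rho(g)\otimes[g]$. On a fixed finite quotient and for large $i$, we may compute the class of $z^\tau$ using $\Fr_{\ell_i}$ in place of $\tau$. This element commutes with $\phi_{\ell_i}$, and it acts on tame inertia by $\ell_i\equiv-1 \pmod{p^i}$. Therefore
\begin{equation}\label{eq:conj}
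\fin_\fl(z^\tau)=\tau\fin_\fl(z),\qquad \sing_\fl(z^\tau)=-\tau\sing_\fl(z).
\end{equation}

\subsection{Global duality}
Put $W_\nn=\ker\big(\loc_v:\HH_\nn(\LL)\to H^1(K_v,\TT)\big)$.

\begin{prop}\label{prop:duality}\
\begin{itemize}
\item[(i)] There is an exact sequence
$$0\lra W_\emptyset\lra W_\nn\xrightarrow{\sing}\TT^\nn\xrightarrow{\ \partial\ }X,$$
where the $\fl$-component of $\partial$ is dual to the map $\Sel(\TT^*)\to\TT^*$ given by evaluation at $(\phi_{\ell_i})$.
\item[(ii)] Let $B=\LL$ or $\oo_\chi$. If $z,z'\in\HH_\nn(B)$ are killed by $\loc_v$, then
$$b(\sing z,\fin z')+b(\fin z,\sing z')=0.$$
\end{itemize}
\end{prop}
\begin{proof}
(i) Let $M=\TT/\mm^m\TT$ and let $i$ be large. Poitou--Tate duality \cite[Theorem~2.3.4]{MR} gives an exact sequence
$$\ker\big(H^1(G_{K,n_i},M)\to H^1(K_v,M)\big)\lra M^\nn\lra\Sel(M^*)^\vee.$$
Take the ultraproduct over $i$ and then the limit over $m$.

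(ii) At each finite level, the local invariants of the cup product of $z$ and $z'^\tau$ under the Weil pairing sum to zero. The terms at $v$ and $\bar v$ vanish, because $z$ is trivial at $v$ and $z'^\tau$ is trivial at $\bar v$.

For $w\mid N'$, the module $H^1(K_w,T_B)$ is $B$-torsion. For $B=\oo_\chi$ this follows from $H^0(K_w,V_{\chi^{\pm1}})=0$ and the local Euler characteristic formula, and the case $B=\LL$ follows by reducing modulo $\gamma-1$. As $B$ is a domain, the term at $w$ vanishes in the limit.

By the formula for the tame symbol and our normalization of $\sigma_\ell$, the term at $\fl$ is
$$\pm\big(\langle\sing_\fl z,\fin_\fl z'^\tau\rangle-\langle\fin_\fl z,\sing_\fl z'^\tau\rangle\big),$$
with a sign independent of $\fl$. Now use \eqref{eq:conj}.
\end{proof}

\subsection{Choosing ultraprimes}
Let $\fP$ be a non-zero prime of $\LL$, and let $\kk$ be the fraction field of $\LL/\fP$. Put $\HH_\nn(\kk)=\HH_\nn(\LL/\fP)\otimes\kk$. If $\gamma=1$ in $\kk$, then $z\mapsto z^\tau$ is a linear involution of this space. Call a subspace \emph{pure} if $\gamma=1$ in $\kk$ and the subspace lies in one eigenspace of this involution.

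\begin{prop}\label{prop:cheb}
Let $Z\subset\HH_\nn(\kk)$ be a non-zero subspace. Let $\mathcal C$ be a countable set of non-zero classes, each lying in some $H^1(G_{K,1},V_\chi)$. There is an ultraprime $\fl\notin\nn$ such that $\nn\cup\{\fl\}$ is a vertex and:
\begin{itemize}
\item[(i)] $\fin_\fl(Z)\neq0$;
\item[(ii)] $\fin_\fl(Z)=T_\kk$, if $\dim Z\geq2$ and $Z$ is not pure;
\item[(iii)] $\fin_\fl(c)\neq0$ for every $c\in\mathcal C$.
\end{itemize}
\end{prop}
\begin{proof}
For $h\in H$, put $e_z(h)=z(h)+z(\tau h\tau)$. Given $h$, Chebotarev's theorem provides framed primes $\ell_i\nmid n_i$ such that $\Fr_{\ell_i}=\tau h_i$ on a prescribed finite Galois extension of $\QQ$. We take this extension to contain $K_i(E[p^i])$, and so large that the finitely many cocycles $G_{K,n_i}\to T_B$, for $B$ a quotient of $\LL/\mm^i$, all factor through it. Then $\fin_\fl(z)=e_z(h)$ for every $B$ and every $z\in\HH_\nn(B)$. It remains to choose $h$.

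Let $z_1,\dots,z_d\in\HH_\nn(\kk)$ be linearly independent. Since $T_\kk$ is absolutely irreducible, Lemma~\ref{lem:basic}(iii) shows that the subgroup $(z_1,\dots,z_d)(H)$ spans $T_\kk^d$ over $\kk$. By polarization, no non-zero linear or quadratic form on $T_\kk^d$ vanishes on this subgroup.

Suppose first that $\gamma\ne1$ in $\kk$. By Lemma~\ref{lem:image}(i), some $g\in G_K$ is trivial on $T$ and acts on $\TT$ by $\gamma$. Then
$$e_z(g^jhg^{-j})=\gamma^jz(h)+\gamma^{-j}z(\tau h\tau)\qquad(j\in\ZZ).$$
As $\gamma\ne\gamma^{-1}$, the map $e_z$ is non-zero whenever $z$ is. Let $z_1,z_2\in Z$ be independent. If $\langle e_{z_1},e_{z_2}\rangle$ vanished on $H$, then so would $\langle z_1,z_2\rangle$, because $\gamma^2$, $1$ and $\gamma^{-2}$ are distinct. The previous paragraph rules this out.

Suppose next that $\gamma=1$ in $\kk$. Write $z=z^++z^-$ for the decomposition into eigenvectors, and $Z^\pm$ for the two projections of $Z$. Then
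$$e_z(h)=(1+\tau)z^+(h)+(1-\tau)z^-(h).$$
The image of $H$ spans $\Hom(Z^+\oplus Z^-,T_\kk)$, which gives (i). In case (ii), the duals of $Z^+$ and $Z^-$ are non-zero subspaces that together span the dual of $Z$. We may therefore choose a functional on each so that the two are independent on $Z$. Hence, for suitable $z_1,z_2\in Z$, the expression $\langle e_{z_1},e_{z_2}\rangle$ is a non-zero quadratic form on $\Hom(Z^+\oplus Z^-,T_\kk)$, and it does not vanish on $H$.

We now have an $h$ satisfying (i) and (ii). For $c\in\mathcal C$, the argument for (i) shows that $e_c:H_0\to V_\chi$ is a non-zero continuous homomorphism. Its kernel has infinite index, hence Haar measure zero. Choose $h_0\in H_0$ outside all these kernels, and replace $h$ by $hh_0^j$ with $j\in p\ZZ_p\subset\widehat\ZZ$. We have $e_z(hh_0^j)=e_z(h)+je_z(h_0)$. Each $c$ excludes at most one value of $j$, and (i) and (ii) exclude finitely many. Since $p\ZZ_p$ is uncountable, some $j$ remains.
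\end{proof}

\section{Kolyvagin derivatives of the $p$-adic $L$-function}
\label{sec:derivatives}
In this section $n$ denotes a square-free product of framed Kolyvagin primes. Put $\cG_n=\Gal(K[np^\infty]/K)$. For $u\in\ZZ_p^\times$, let $\iota_u$ be the element of the inertia subgroup of $G_{K_v}^{\mathrm{ab}}$ that acts on $\mu_{p^\infty}$ by $u$. Let $\varphi\in G_{K_v}^{\mathrm{ab}}$ be the Frobenius element that fixes $\mu_{p^\infty}$. We use the same symbols for their images in $\cG_n$. The group $\Gal(K[np^\infty]/K[1])$ is the direct product of $\{\iota_u\}\cong\ZZ_p^\times$ and of the cyclic groups of order $\ell+1$ generated by the $\sigma_\ell$, for $\ell\mid n$.

\subsection{Heegner points on Serre--Tate discs}
We use Serre--Tate theory as in \cite{Kat} and \cite[\S3]{CH}. Let $\mathcal X$ be the ordinary locus of $X_0(N')$, a formal scheme over $\Zur$. Adjoining the connected part of the $(N/N')$-torsion maps $\mathcal X$ into the smooth locus of $X_0(N)$, compatibly with $q$-expansions at $\infty$. Since $\bar v\nmid\mathfrak N$, the points $x_n$ lie in the image, and they are canonical lifts.

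A \emph{disc} is a map $t\mapsto x(t)$ from $\widehat{\mathbb G}_m$ to $\mathcal X$ given by an isomorphism of formal groups between $\widehat{\mathbb G}_m$ and the deformation space of an ordinary point. Fix a disc $x_1(t)$ with $x_1(1)=x_1$. The isogeny $\mathbb C/\oo_n\to\mathbb C/\oo_K$ has degree prime to $p$, so it transports $x_1(t)$ to a disc $x_n(t)$ with $x_n(1)=x_n$.

The point $x_n(\zeta_{p^a})$ has complex multiplication by $\oo_{np^a}$. It is rational over $K[np^a]$, also as a point of $X_0(N)$, because its level structure at $p$ is determined by the action of $K$. For each $s\in\cG_n$ there is a unique disc $x_n^s$ such that
$$x_n^s(\zeta_{p^a})=s\big(x_n(\zeta_{p^a})\big)\quad\text{for all }a\geq0.$$
Indeed, $s$ is the product of some $\iota_u$ and the Artin symbol of an id\`ele prime to $Np$. The first acts by $t\mapsto t^u$, since discs are defined over $\Zur$. The second acts through a prime-to-$p$ isogeny, by Shimura reciprocity. Note that $x_n^{\varphi s}$ is the $\varphi$-conjugate of $x_n^s$.

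Put $y_{n,a}=\pi_E(x_n(\zeta_{p^a}))$. For $\ell\mid n$, the conjugates of $x_n(\zeta_{p^a})$ under $\sigma_\ell$ make up the divisor $T_\ell\,x_{n/\ell}(\zeta_{p^a})$. As in \cite[Proposition~3.7]{Gro}, it follows that
\begin{equation}\label{eq:ES}
\sum_{j=0}^{\ell}\sigma_\ell^j\,y_{n,a}=a_\ell\,y_{n/\ell,a},\qquad \widetilde y_{n,a}=\Fr_\ell\,\widetilde y_{n/\ell,a},
\end{equation}
where the tilde denotes reduction at any prime above $\ell$.

Let $\log$ be the logarithm of $E$ for the differential that pulls back to $\omega_E=f_E\,dq/q$, and put $\Log=\log\circ\,\pi_E$. By the N\'eron mapping property, $\Log$ is analytic on each disc, with differential $\omega_E$. Through the map $\mathcal X\to X_0(N)$, the form $f_E$ is a $p$-adic modular form of weight two and tame level $N'$. Taking a limit of its images under powers of $q\,d/dq$ shows that
$$\cF=\sum_{p\nmid m}m^{-1}a_mq^m$$
is a function on $\mathcal X$.

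Let $\Phi:\mathcal X\to\mathcal X$ be the quotient by the canonical subgroup, and put $\Av=p^{-1}\Phi^*\Phi_*$. This operator averages over $q\mapsto\zeta q$ on $q$-expansions and over $t\mapsto\zeta t$ on discs, where $\zeta\in\mu_p$. Put $\epsilon=1$ if $p\nmid N$, and $\epsilon=0$ otherwise. The next lemma is the usual computation behind the $p$-adic Waldspurger formula; compare \cite{BDP}, \cite{LZZ} and \cite[\S4.5]{BT}.

\begin{lemma}\label{lem:log}
On each disc we have
$$\cF=\Log-\Av\Log=p^{-1}\big(p-a_p\Phi^*+\epsilon\,\Phi^{*2}\big)\Log.$$
\end{lemma}
\begin{proof}
On $q$-expansions we see that $d\cF=\omega_E-\Av\omega_E$ and $\Av\cF=0$. Thus $\cF$ and $\Log-\Av\Log$ have the same differential on a disc, and both have average zero. So they are equal. The Hecke correspondence at $p$ is $\Phi_*+\epsilon\Phi^*$, and it multiplies $\Log$ by $a_p$. This gives the second equality.
\end{proof}

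\subsection{The derived measures}
For $s\in\cG_n$, define a $\Zur$-valued measure $\mu_{n,s}$ on $\ZZ_p$ by $\cF(x_n^s(t))=\int t^u\,d\mu_{n,s}(u)$. It is supported on $\ZZ_p^\times$, because $\Av\cF=0$. Put
$$\cL_n(s)=[s]^{-1}\int_{\ZZ_p^\times}[\iota_u]\,d\mu_{n,s}(u)\in\Lur,$$
and extend $\cL_n$ linearly to $\ZZ[\cG_n]$. Letting $\varphi$ act on the coefficients of $\Lur$, we have
\begin{equation}\label{eq:equiv}
\cL_n(s\iota_u)=\cL_n(s),\qquad\varphi(\cL_n(s))=[\varphi]\,\cL_n(\varphi s).
\end{equation}
Put $D_\ell=\sum_{j=1}^\ell j\sigma_\ell^j$ and $D_n=\prod_{\ell\mid n}D_\ell$, so that
\begin{equation}\label{eq:telescope}
(\sigma_\ell-1)D_\ell=\ell+1-\sum_{j=0}^\ell\sigma_\ell^j.
\end{equation}
Choose a set $\mathcal R\subset\cG_n$ of lifts of the elements of $\Gal(K[1]/K)$.

\begin{define}\label{def:delta}
Put $\delta_n=\sum_{s\in\mathcal R}\cL_n(sD_n)\in\Lur$ and $\cL=\delta_1$.
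\end{define}

Kolyvagin's derived point is $P_n=\sum_{s\in\mathcal R}sD_ny_n$. For a ramified character $\chi$ of $\Gamma$ of finite order and conductor $p^a$, we likewise put
$$P_{n,\chi}=\sum_{s\in\mathcal R}\ \sum_{u\in(\ZZ/p^a)^\times}s\iota_uD_ny_{n,a}\otimes\chi(s\iota_u)^{-1}\ \in E(K[np^a])\otimes\ZZ[\chi].$$
Let $L_a=\Zur[1/p](\zeta_{p^a})$. This field contains $K[np^a]$ for every $n$. The Gauss sum $\mathfrak g_\chi=\sum_u\zeta_{p^a}^u\otimes\chi(\iota_u)^{-1}$ is invertible in $L_a\otimes\ZZ[\chi]$.

\begin{prop}\label{prop:interp}\
\begin{itemize}
\item[(i)] $\log P_{n,\chi}=\mathfrak g_\chi\cdot\chi(\delta_n)$ in $L_a\otimes\ZZ[\chi]$.
\item[(ii)] $p\cdot\mathbf 1(\delta_n)=\log\big((p-a_p\varphi+\epsilon\varphi^2)P_n\big)$.
\item[(iii)] There is a unit $\Omega\in\Lur$, independent of $n$, such that $\Omega^{-1}\delta_n\in\LL+p^{M(n)}\Lur$.
\end{itemize}
\end{prop}
\begin{proof}
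(i) We have $\log(s\iota_uy_{n,a})=\Log x_n^s(\zeta_{p^a}^u)$. The value of $\Av\Log$ at this point depends only on $u$ modulo $p^{a-1}$, so it contributes nothing to the sum against $\chi^{-1}$. By Lemma~\ref{lem:log} we may therefore replace $\Log$ by $\cF$. Now use the identity $\sum_u\chi(\iota_u)^{-1}\zeta_{p^a}^{uu'}=\mathfrak g_\chi\,\chi(\iota_{u'})$ for $u'\in\ZZ_p^\times$.

(ii) We have $\mathbf 1(\cL_n(s))=\cF(sx_n)$, and $\Phi$ acts as $\varphi$ on canonical lifts. Apply Lemma~\ref{lem:log}.

(iii) By \eqref{eq:ES} and Lemma~\ref{lem:log}, the transforms of the measures $\sum_j\mu_{n,s\sigma_\ell^j}$ and $a_\ell\,\mu_{n/\ell,s}$ agree at all $p$-power roots of unity. So these measures are equal. With \eqref{eq:equiv} and \eqref{eq:telescope}, this shows that $\delta_n$ modulo $p^{M(n)}$ does not depend on $\mathcal R$. Comparing $\mathcal R$ with $\varphi\mathcal R$ gives $\varphi(\delta_n)\equiv[\varphi]\delta_n$ modulo $p^{M(n)}$.

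Since $\varphi-1$ is surjective on $\overline\FF_p$, successive approximation gives a unit $\Omega$ with $\varphi(\Omega)=[\varphi]\Omega$. Then $\Omega^{-1}\delta_n$ is fixed by $\varphi$ modulo $p^{M(n)}$, as required.
\end{proof}

\subsection{Reduction modulo $p$}
Let $\oo$ be the ring of integers of a sufficiently large finite extension of $\Zur[1/p]$, with uniformizer $\varpi$. All newforms below have trivial character. Let $g$ be a newform of weight $2r$ and $w\nmid p$ a prime of $K$. Write the local factor of $L(g/K,s)$ at $w$ as $P_w(\mathbf Nw^{-s})^{-1}$, and put
$$\cP_w(g)=P_w(\mathbf Nw^{-r}[\Fr_w]).$$
If $w$ is split, then $[\Fr_w]=[\Fr_{\bar w}]^{-1}\neq1$. Hence $\cP_w(g)$ and $\cP_{\bar w}(g)$ have $\mu$-invariant zero and the same $\lambda$-invariant.

The construction of $\cL$ applies, linearly, to any $\oo$-valued $p$-adic modular function $\cF'$ with $\Av\cF'=0$ whose tame level divides a power of $N'$. Call the result $\cL(\cF')$. If the level of $g$ divides $N'$, put
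$$\cL(g)=\cL\Big(\sum_{p\nmid m}m^{-r}a_m(g)q^m\Big).$$
Up to a unit and the involution $\gamma\mapsto\gamma^{-1}$, this is the measure of \cite[\S3.3]{CH} with its auxiliary twist removed. Hsieh \cite[Theorem~B]{Hsi} proved that $\mu(\cL(g))=0$ if the residual representation of $g$ is absolutely irreducible on $G_K$.

\begin{prop}\label{prop:g0}
There is a newform $g_0$ of level dividing $N'$ and weight $2r$, where $r\equiv1\pmod{p-1}$, such that $a_m(g_0)\equiv a_m\pmod\varpi$ for all $m$ prime to $Np$. Moreover $\mu(\cL)=\mu(\cL(g_0))=0$, and
\begin{equation}\label{eq:lambda}
2\lambda(\cL)+\sum_{w\mid N'}\lambda(\cP_w(f_E))=2\lambda(\cL(g_0))+\sum_{w\mid N'}\lambda(\cP_w(g_0)).
\end{equation}
\end{prop}
\begin{proof}
Multiply the reduction of $f_E$ on $\mathcal X$ by a large even power of the Hasse invariant. The result is a cusp form modulo $p$ of level $\Gamma_0(N')$ and weight $2r$, with $r\equiv1\pmod{p-1}$. It lifts to characteristic zero because $p\geq5$, and the Deligne--Serre lemma gives $g_0$.

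For a prime $\ell\mid N'$, the substitution $q\mapsto q^\ell$ corresponds to the quotient by the subgroup of order $\ell$ in the level structure. On our discs this is the action of a Frobenius element above $\ell$. It therefore multiplies $\cL(\cF')$ by $[\Fr_w]$, for a prime $w\mid\ell$ independent of $\cF'$. So deleting the terms with $(m,N')>1$ multiplies $\cL$ by $\prod\cP_w(f_E)$ and $\cL(g_0)$ by $\prod\cP_w(g_0)$, with one $w$ above each $\ell\mid N'$.

After this deletion the two $q$-expansions are congruent modulo $\varpi$. By the $q$-expansion principle, so are the two measures. The remaining assertions follow from Hsieh's theorem.
\end{proof}

\subsection{The derived classes}
By \eqref{eq:ES} and \eqref{eq:telescope}, the point $P_{n,\chi}$ is invariant modulo $p^{M(n)}$ under the action of $G_K$ twisted by $\chi^{-1}$. By Lemma~\ref{lem:image}(i), $E$ has no $p$-torsion over abelian extensions of $K$. Hence the Kummer class of $P_{n,\chi}$ descends uniquely to a class
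$$\kappa_{n,\chi}\in H^1(G_{K,n},T_\chi/p^{M(n)}).$$
The class $\kappa_n$ of the introduction is obtained from $P_n$ in the same way.

For a vertex $\nn$, the classes $\kappa_{n_i,\chi}$ define an element $\kappa_{\nn,\chi}\in\HH_\nn(\oo_\chi)$. By Proposition~\ref{prop:interp}(iii) and the compactness of $\LL$, we may also define
$$\delta_\nn=\lim\nolimits_{\mathcal U}\Omega^{-1}\delta_{n_i}\in\LL.$$
In particular $\delta_\emptyset=\Omega^{-1}\cL\neq0$. Let $\Xi$ be the set of ramified characters $\chi$ of finite order with $\chi(\delta_\emptyset)\neq0$. It contains all but finitely many characters of finite order.

\begin{lemma}\label{lem:local}
Let $\chi\in\Xi$.
\begin{itemize}
\item[(i)] For $\fl\in\nn$ we have $\fin_\fl\kappa_{\nn,\chi}=0$ and $\sing_\fl\kappa_{\nn,\chi}=\tau\fin_\fl\kappa_{\nn\setminus\fl,\chi}$.
\item[(ii)] In $H^1(K_v,V_\chi)$ we have $\loc_v\kappa_{\emptyset,\chi}\neq0$ and
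$$\chi(\delta_\emptyset)\loc_v\kappa_{\nn,\chi}=\chi(\delta_\nn)\loc_v\kappa_{\emptyset,\chi}.$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) This is Kolyvagin's computation; compare \cite[\S6]{Gro} and \cite[\S1.7]{How}. Work modulo $p^m$, with $n=n_i$ and $\ell=\ell_i$ for large $i$. Put $P=P_{n,\chi}$ and $P'=P_{n/\ell,\chi}$, and choose $Z$ and $Z'$ with $p^mZ=P$ and $p^mZ'=P'$. The class $\kappa_{n,\chi}$ is represented by
$$g\longmapsto(g-1)Z-\frac{(g-1)P}{p^m},$$
where the division is the unique one in $E(K[np^a])\otimes\ZZ[\chi]$. We compute its values after reduction at the chosen prime above $\ell$, which is injective on $p$-power torsion.

The element $\phi_\ell$ fixes $P$, so the value at $\phi_\ell$ is $(\Fr_\ell^2-1)\widetilde Z$. This depends only on the class of $\widetilde P$ in $\widetilde E(\FF_{\ell^2})\otimes\ZZ[\chi]/p^m$. That class is zero, since $D_\ell$ acts on reductions as $\ell(\ell+1)/2$.

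By \eqref{eq:ES} and \eqref{eq:telescope}, the value at $\sigma_\ell$ is $(a_\ell-(\ell+1)\Fr_\ell)\widetilde Z'$. On $\widetilde E$ we have
$$\Fr_\ell\big(a_\ell-(\ell+1)\Fr_\ell\big)=-\ell(\Fr_\ell^2-1).$$
Since $\Fr_\ell=\tau$ and $\ell=-1$ on $E[p^m]$, we get $\tau\kappa_{n,\chi}(\sigma_\ell)=\kappa_{n/\ell,\chi}(\phi_\ell)$.

(ii) The first assertion holds because $\log P_{1,\chi}\ne0$, by Proposition~\ref{prop:interp}(i). For the second, fix $m$ and choose $\alpha,\beta\in\ZZ[\chi]$ congruent to $\chi(\delta_\emptyset),\chi(\delta_\nn)$ modulo $p^m$. Put $Z_i=\alpha P_{n_i,\chi}-\beta P_{1,\chi}$. By the same proposition, $\log Z_i\in p^m\oo_{L_a}\otimes\ZZ[\chi]$ for almost all $i$.

The image of $\log$ on $E(L_a)$ is open. Its kernel is the torsion subgroup, which is the sum of a $p$-divisible group and a finite group. Hence $p^cZ_i\in p^mE(L_a)\otimes\ZZ[\chi]$, with $c$ independent of $m$ and $i$.

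The kernel of the restriction map from $H^1(K_v,T_\chi/p^m)$ to $H^1(L_a,T_\chi/p^m)$ has exponent bounded independently of $m$. Indeed, $L_a$ is the completed maximal unramified extension of the fixed finite extension $K[p^a]_v$ of $K_v$. The unramified $H^1$ of $K[p^a]_v$ has the same order as its $H^0$, which is bounded.

Thus a fixed power of $p$ kills the difference of the two sides of (ii) modulo every $p^m$.
\end{proof}

\subsection{The Pfaffian formula}
Call an ultraprime $\fl$ \emph{generic} if $\fin_\fl\kappa_{\emptyset,\chi}\neq0$ for all $\chi\in\Xi$, and call a vertex generic if all its members are. By Lemma~\ref{lem:local}(ii), the ultraprime in Proposition~\ref{prop:cheb} can always be chosen generic.

Fix a basis $e_1,e_2$ of $T$ with $\langle e_1,e_2\rangle=1$. Pfaffians on $T_Q^\nn$ are taken with respect to the basis obtained by listing $e_1,e_2$ for each $\fl\in\nn$ in turn. The order of the $\fl$ does not matter.

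\begin{thm}\label{thm:main}\
\begin{itemize}
\item[(i)] $X$ is torsion and $W_\emptyset=0$. For every vertex $\nn$, the map $\sing:W_\nn\otimes Q\to T_Q^\nn$ is an isomorphism, and
$$\omega_\nn(x,y)=b\big(\fin(\sing^{-1}x),y\big)$$
is an alternating form on $T_Q^\nn$.
\item[(ii)] If $\nn$ is generic, then $\delta_\nn=\Pf(\omega_\nn)\,\delta_\emptyset$.
\item[(iii)] For every height one prime $\fP$ of $\LL$ there is a generic vertex $\nn$ such that
$$2\ord_\fP\Pf(\omega_\nn)=-\length X_\fP.$$
\end{itemize}
\end{thm}

We prove this in Section~\ref{sec:core}, after drawing its consequences.

\section{Applications of the Pfaffian formula}
\subsection{The upper bound}
\begin{thm}\label{thm:upper}
The module $X$ is torsion, $\mu(X)=0$, and $\ch_\LL(X)$ divides $\cL^2$. If the two have the same order at $\gamma-1$, then $\loc_v\kappa_n\neq0$ for some $n$.
\end{thm}
\begin{proof}
For each height one prime $\fP$, Theorem~\ref{thm:main} gives a vertex $\nn$ with
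$$2\ord_\fP\delta_\emptyset-\length X_\fP=2\ord_\fP\delta_\nn\geq0.$$
This proves the divisibility, and $\mu(X)=0$ follows from Proposition~\ref{prop:g0}.

Suppose that equality holds at $\fP=(\gamma-1)$. Then $\mathbf 1(\delta_\nn)\neq0$, so the valuation of $\mathbf 1(\delta_{n_i})$ takes a fixed finite value for almost all $i$.

The operator $p-a_p\varphi+\epsilon\varphi^2$ kills the $\overline\FF_p$-points of the identity component of the special fibre of the N\'eron model, whether this component is an elliptic curve, a torus or $\mathbb G_a$. The component group is finite. Hence $\log\circ\,(p-a_p\varphi+\epsilon\varphi^2)$ is bounded on $E(\Zur[1/p])$.

If $\loc_v\kappa_{n_i}=0$, then $P_{n_i}\in p^iE(\Zur[1/p])$. By Proposition~\ref{prop:interp}(ii), the valuation of $\mathbf 1(\delta_{n_i})$ is then at least $i-c$, with $c$ independent of $i$. So $\loc_v\kappa_{n_i}\ne0$ for almost all $i$.
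\end{proof}

\subsection{The two-variable theory}
Let $\Gamma_K$ be the Galois group of the $\ZZ_p^2$-extension of $K$, and let $\Gamma^+$ be the kernel of $\Gamma_K\to\Gamma$. Choose a generator $\gamma^+$ of $\Gamma^+$. Put
$$\vartheta=\gamma^+-1,\qquad R=\oo[[\Gamma_K]],\qquad\overline R=R/\varpi.$$
From now on the Euler factors $\cP_w(g)$ are viewed in $R$, and $\lambda$-invariants refer to images modulo $\vartheta$. If $w$ is not split, the image of $\Fr_w$ is a non-trivial element of $\Gamma^+$. In that case $\cP_w(g)$ reduces in $\overline R$ to a unit times a power of $\vartheta$.

Let $g$ be a newform of weight $2r$ and level $N_g$ prime to $pD_K$, whose residual representation is absolutely irreducible on $G_K$. Let $T_g$ be a lattice in the self-dual twist of its Galois representation. Put $\TT_g=T_g\otimes\ZZ_p[[\Gamma_K]]$, with the same convention for the action as for $\TT$.

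Let $S$ be a finite set of primes of $K$ not dividing $p$. Let $X_K^S(g)$ be the dual of the group of classes in $H^1(K,\TT_g^*)$ that are trivial at $\bar v$ and unramified outside $S\cup\{v\}$. We extend scalars to $R$ without comment.

The corresponding $p$-adic $L$-function $\cL_K(g)$ is the product of three factors: the class number of $K$, the anticyclotomic Katz $p$-adic $L$-function, and Hida's Rankin--Selberg $p$-adic $L$-function \cite{Hid} of $g$ and the CM family $\mathbf h$ of tame level $|D_K|$, in the range where $\mathbf h$ has the larger weight. See \cite[Definition~1.4.3]{CGS} and \cite{FW}. Put $\cL_K^S(g)=\cL_K(g)\prod_{w\in S}\cP_w(g)$.

\begin{thm}[Fouquet--Wan {\cite[Theorem~4.41]{FW}}; see also \cite{Wan}]\label{thm:FW}
Let $g$ be as above. Suppose that $2$ splits in $K$, that some prime dividing $N_g$ is not split in $K$, and that every such prime divides $N_g$ exactly once. Then there is a non-zero $\xi\in\oo[[\Gamma^+]]$ such that
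$$\xi\cdot\ch_R\big(X_K^S(g)\big)\subset\big(\cL_K^S(g)\big).$$
\end{thm}

The theorem is stated there for $S=\emptyset$, as an inclusion away from the height one primes pulled back from $\oo[[\Gamma^+]]$. Enlarging $S$ multiplies both sides by the same Euler factors, by the usual global duality argument \cite[\S2]{GV}.

We also need two known properties of $\cL_K(g)$.

\begin{prop}\label{prop:hida}\
\begin{itemize}
\item[(i)] We have $\cL_K(g)\in R$. Let $g'$ be a second such newform of the same weight. Let $S$ be the set of primes dividing an integer $M$ that is prime to $p$ and divisible by $N_gN_{g'}D_K$. If $a_m(g)\equiv a_m(g')\pmod\varpi$ for all $m$ prime to $Mp$, then $\cL_K^S(g)$ and $\cL_K^S(g')$ generate the same ideal of $\overline R$.
\item[(ii)] If $N_g$ divides $N'$, then $\cL_K(g)$ modulo $\vartheta$ equals $\cL(g)^2$, up to a unit and the involution $\gamma\mapsto\gamma^{-1}$.
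\end{itemize}
\end{prop}
\begin{proof}
(i) Replace $M$ by a sufficiently large power. Hida's construction \cite[Theorem~5.1]{Hid} is a linear operation on $p$-adic cusp forms of weight $2r$ and tame level $M$. One applies the tame Atkin--Lehner operator, multiplies by an Eisenstein measure, takes the ordinary projection and the trace to tame level $|D_K|$, and extracts the coefficient of $\mathbf h$.

Every step but the last preserves integrality. The denominator in the last step divides the congruence power series of $\mathbf h$. This in turn divides the product of the class number and the anticyclotomic Katz $p$-adic $L$-function; see the proof of \cite[Lemma~1.4.4]{CGS}. After multiplication by this product we thus have an $\oo$-linear map from integral forms to $R$. The integrality of $\cL_K(g)$ follows from the same bound on the denominator, as in that lemma.

By Rankin's unfolding at level $M$, this linear map sends $\sum_{(m,Mp)=1}a_m(g)q^m$ to a unit multiple of $\cL_K^S(g)$, and likewise for $g'$. The two inputs are congruent, so the outputs are too. The same linearity is used in weight two in \cite{LMX}.

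(ii) This is the comparison of interpolation formulas in \cite[Proposition~1.4.5]{CGS}; for higher weight see also \cite[\S4.1]{CLW2} and \cite[Theorem~B]{Xu}. It does not involve the slope of $g$. At an unramified anticyclotomic character of type $(j,-j)$ with $j\geq r$, both sides interpolate the same central value, with the same Euler factor at $p$ and the same factor $\Gamma(j+r)\Gamma(j-r+1)$. The Petersson norm in Hida's formula is cancelled by the class number and the Katz factor, and none of these three depends on $g$.
\end{proof}

\subsection{The lower bound}
Theorem~\ref{thm:FW} applies neither to $f_E$ nor to the form $g_0$ of Proposition~\ref{prop:g0}, since all primes in their levels split. Fix a Kolyvagin prime $\ell_0$.

\begin{lemma}\label{lem:raise}
There is a newform $g$, of the same weight as $g_0$, such that $\ell_0\mid N_g\mid N'\ell_0$ and $a_m(g)\equiv a_m\pmod\varpi$ for all $m$ prime to $Np\ell_0$.
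\end{lemma}
\begin{proof}
We recall Ribet's argument \cite{Rib,Dia}, because the weight is not small compared with $p$. Let $\mathcal V$ be $\mathrm{Sym}^{2r-2}\oo^2$ or its dual. Let $H_{\mathcal V}(M)$ be the localization of $H^1(\Gamma_0(M),\mathcal V)$ at the maximal ideal attached to $g_0$ in the Hecke algebra away from $Np\ell_0$. This ideal is not Eisenstein and $p\geq5$. Hence these modules are free over $\oo$, and the two choices of $\mathcal V$ give dual modules.

The degeneracy map $H_{\mathcal V}(N')^2\to H_{\mathcal V}(N'\ell_0)$ is injective modulo $\varpi$, by Ihara's lemma. Indeed, in any weight its kernel comes from the cohomology of a congruence subgroup of $\mathrm{SL}_2(\ZZ[1/\ell_0])$, which is Eisenstein by the congruence subgroup property.

If no $g$ existed, the two sides would have the same rank, so the map would be an isomorphism for both choices of $\mathcal V$. By duality, the trace map in the opposite direction would be an isomorphism as well. But their composite is a $2\times2$ matrix whose entries are unit multiples of $\ell_0+1$ and $T_{\ell_0}$. Both lie in the maximal ideal and $H_{\mathcal V}(N')\neq0$, so this is impossible.
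\end{proof}

To compare Selmer groups without error terms at $\bar v$, we use relative cohomology. Let $S$ contain the set $S_0$ of primes dividing $N'$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S\cup\{v,\bar v\}$. For a compact $G_S$-module $M$, put
$$Y^S(M)=\{\text{continuous cocycles }G_S\to M^*\text{ that vanish on }G_{K_{\bar v}}\}^\vee.$$
The group in braces is $H^1(G_S,G_{K_{\bar v}};M^*)$. It surjects onto the group of classes that are trivial at $\bar v$, with kernel a quotient of $H^0(K_{\bar v},M^*)$. It is immediate from the definition that
\begin{equation}\label{eq:basechange}
Y^S(M)/J\,Y^S(M)=Y^S(M/JM)
\end{equation}
for every ideal $J$ of the coefficient ring. Put $Y=Y^{S_0}(\TT)$.

\begin{lemma}\label{lem:Y}
$\dim_{\FF_p}Y/pY\leq\lambda(X)+\sum_{w\in S_0}\lambda(\cP_w(f_E))$.
\end{lemma}
\begin{proof}
For $w\in S_0$, the dual of $H^1(K_w,\TT^*)$ has characteristic ideal $(\cP_w(f_E))$, by the local computation in \cite[Proposition~2.4]{GV}. The group $H^0(K_{\bar v},\TT^*)$ is finite by Lemma~\ref{lem:image}(iii). With Theorem~\ref{thm:upper}, this shows that $Y$ is torsion, that $\mu(Y)=0$, and that $\lambda(Y)$ is at most the right side. It remains to prove that $Y$ has no non-zero finite submodule.

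The dual of the relative cochain complex of $\TT^*$ is a perfect complex over $\LL$. Its derived reduction modulo $\mm$ is dual to the relative cochain complex of $E[p]$. The latter has no $H^0$. It has no $H^3$, by Poitou--Tate duality and the vanishing of $E(K)[p]$. Its Euler characteristic is zero, since the global one and the local one at $\bar v$ both equal $-2$.

Hence $Y$ has a square presentation matrix. Being torsion, it has projective dimension at most one, and so no non-zero finite submodule.
\end{proof}

\begin{prop}\label{prop:lower}
Assume \textup{(\textbf{H.2})}. Then $\lambda(X)\geq2\lambda(\cL)$.
\end{prop}
\begin{proof}
Let $\Theta$ be the image of $\cL_K^{S_0}(g_0)$ in $\overline R$. By Proposition~\ref{prop:hida}(ii) and Proposition~\ref{prop:g0}, $\Theta$ is not divisible by $\vartheta$. Its image in $\overline R/\vartheta=\overline\FF_p[[\gamma-1]]$ has valuation equal to either side of \eqref{eq:lambda}.

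Take $g$ as in Lemma~\ref{lem:raise}, and let $S$ be the set of primes dividing $N'\ell_0D_K$. The primes in $S\setminus S_0$ are not split. By Proposition~\ref{prop:hida}(i), the image of $\cL_K^S(g)$ in $\overline R$ is therefore a unit times $\vartheta^j\Theta$ for some $j$. In particular $\varpi\nmid\cL_K^S(g)$.

The form $g$ satisfies the hypotheses of Theorem~\ref{thm:FW}. Since $R$ is factorial, we may take $\xi$ there to be prime to $\varpi$. It then reduces to a unit times a power of $\vartheta$. As $Y^S(\TT_g)$ surjects onto $X_K^S(g)$, and a Fitting ideal is contained in the characteristic ideal, we have
$$\xi\cdot\Fitt_R Y^S(\TT_g)\subset(\cL_K^S(g)).$$

Put $\overline M=E[p]\otimes\FF_p[[\Gamma_K]]$. Since $r\equiv1\pmod{p-1}$, this is the reduction of $\TT_g$, up to extension of scalars. Reducing the last inclusion and using \eqref{eq:basechange}, we obtain
$$\Fitt_{\overline R}Y^S(\overline M)\subset\Theta\,\overline R[1/\vartheta].$$
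The kernel of the surjection $Y^S(\overline M)\to Y^{S_0}(\overline M)$ is dual to a subgroup of
$$\bigoplus_{w\in S\setminus S_0}H^1(I_w,\overline M^*)^{\Fr_w=1}=\bigoplus_{w\in S\setminus S_0}\overline M^*(-1)^{\Fr_w=1}.$$
For each such $w$, a power of $\Fr_w$ acts on $\overline M^*(-1)$ as a non-trivial element of $\Gamma^+$. So the kernel is killed by a power of $\vartheta$, and the inclusion holds with $S_0$ in place of $S$. Because $\vartheta$ is a prime of $\overline R$ not dividing $\Theta$, it follows that
$$\Fitt_{\overline R}Y^{S_0}(\overline M)\subset\Theta\,\overline R.$$
Now reduce modulo $\vartheta$ and use \eqref{eq:basechange} again. This gives
$$\dim_{\FF_p}Y/pY\ \geq\ 2\lambda(\cL)+\sum_{w\in S_0}\lambda(\cP_w(f_E)),$$
and Lemma~\ref{lem:Y} finishes the proof.
\end{proof}

\subsection{The main conjecture and Kolyvagin's conjecture}
\begin{thm}\label{thm:final}
Assume \textup{(\textbf{H.2})}. Then $\ch_\LL(X)\Lur=(\cL^2)$, and $\loc_v\kappa_n\neq0$ for some $n$.
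\end{thm}
\begin{proof}
By Theorem~\ref{thm:upper}, the quotient of $\cL^2$ by a generator of $\ch_\LL(X)$ lies in $\Lur$. Its $\mu$-invariant is zero by Proposition~\ref{prop:g0}, and its $\lambda$-invariant is zero by Proposition~\ref{prop:lower}. So it is a unit. The second assertion now follows from Theorem~\ref{thm:upper}.
\end{proof}

\section{Core vertices and the proof of the Pfaffian formula}
\label{sec:core}
We now prove the three parts of Theorem~\ref{thm:main}, using only Sections~\ref{sec:selmer} and~\ref{sec:derivatives}.

\subsection{The Selmer module is torsion}
\begin{lemma}\label{lem:inj}
For $\chi\in\Xi$, the map $\loc_v$ is injective on $H^1(G_{K,1},V_\chi)$.
\end{lemma}
\begin{proof}
Suppose that $c\ne0$ lies in the kernel, and put $\kappa=\kappa_{\emptyset,\chi}$. By Lemma~\ref{lem:local}(ii), the classes $c$ and $\kappa$ are independent. As $\chi\neq\mathbf 1$, Proposition~\ref{prop:cheb} gives an ultraprime $\fl$ with $\langle\fin_\fl c,\fin_\fl\kappa\rangle\neq0$. By Lemma~\ref{lem:local}, the class
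$$z=\kappa_{\{\fl\},\chi}-\frac{\chi(\delta_{\{\fl\}})}{\chi(\delta_\emptyset)}\,\kappa$$
is trivial at $v$ and has $\sing_\fl z=\tau\fin_\fl\kappa$. Apply Proposition~\ref{prop:duality}(ii) to integral multiples of $c$ and $z$. It gives
$$0=b(\fin_\fl c,\tau\fin_\fl\kappa)=\langle\fin_\fl c,\fin_\fl\kappa\rangle,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
For $\chi\in\Xi$, an element of $W_\emptyset$ maps to zero in the torsion-free module $H^1(G_{K,1},T_\chi)$, by Lemma~\ref{lem:inj}. By Lemma~\ref{lem:basic}(ii), it is then divisible by infinitely many distinct primes in the finitely generated torsion-free module $H^1(G_{K,1},\TT)$. Hence $W_\emptyset=0$.

Poitou--Tate duality now gives an exact sequence
$$0\lra H^1(G_{K,1},\TT)\lra H^1(K_v,\TT)\lra X\lra H^2(G_{K,1},\TT).$$
By the Euler characteristic formulas and Lemma~\ref{lem:image}(iii), the local term has rank two, and the rank of the global $H^1$ exceeds that of the global $H^2$ by two. The global ranks must therefore be two and zero, so $X$ is torsion. The remaining assertions follow from Proposition~\ref{prop:duality}.
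\end{proof}

\subsection{Solving the Kolyvagin relations}
The relations of Lemma~\ref{lem:local}(i) determine the derived classes, and they can be solved by linear algebra.

\begin{lemma}\label{lem:pf}
Let $\kk$ be a field, and let $U=\kk u_0\oplus\bigoplus_{\fl\in\nn}U_\fl$. Suppose that each $U_\fl$ is a plane with an alternating form $\langle\,,\rangle$ and a basis $e_1,e_2$ such that $\langle e_1,e_2\rangle=1$. Let $\omega$ be an alternating form on $U$ with $\omega(u_0,U_\fl)\ne0$ for every $\fl$. For $I\subset\nn$, put $U_I=\bigoplus_{\fl\in I}U_\fl$.

Suppose given vectors $u_I\in\kk u_0\oplus U_I$, with $u_\emptyset=u_0$, such that for all $\fl\in I$ and $y\in U_\fl$,
\begin{equation}\label{eq:relations}
\omega(u_I,y)=0,\qquad\langle(u_I)_\fl,y\rangle=-\omega(u_{I\setminus\fl},y).
\end{equation}
Then the coefficient of $u_0$ in $u_I$ is $\Pf(\omega|_{U_I})$.
\end{lemma}
\begin{proof}
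There is at most one such family. Indeed, suppose that two families agree on all proper subsets of $I\neq\emptyset$. By the second relation, their difference at $I$ is a multiple of $u_0$. By the first relation, that multiple is zero.

We now exhibit a solution. Write $\Pf(w_1,\dots,w_{2d})$ for the Pfaffian of the matrix $(\omega(w_i,w_j))$. Let $w_0=u_0$, and let $w_1,\dots,w_{2d}$ list the chosen bases of the $U_\fl$ for $\fl\in I$. Put
$$u'_I=\sum_{j=0}^{2d}(-1)^j\Pf(w_0,\dots,\widehat{w_j},\dots,w_{2d})\,w_j.$$
This does not depend on the order of the $\fl$. Expansion along the last column gives
$$\omega(u'_I,y)=\Pf(w_0,\dots,w_{2d},y)\quad\text{for all }y\in U.$$
The right side vanishes for $y\in U_I$, which is the first relation.

For the second relation, list $\fl$ last. The last formula, applied to $I\setminus\fl$, shows that
$$(u'_I)_\fl=-\omega(u'_{I\setminus\fl},e_2)\,e_1+\omega(u'_{I\setminus\fl},e_1)\,e_2.$$
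Pairing with $e_1$ and $e_2$ gives the relation. Hence $u_I=u'_I$, and the coefficient of $u_0$ is $\Pf(w_1,\dots,w_{2d})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose a non-zero $\xi\in\LL$ that kills $X$. Then $\xi\TT^\nn\subset\sing(W_\nn)$, by Proposition~\ref{prop:duality}(i). Let $\chi\in\Xi$ satisfy $\chi(\xi)\neq0$, and put $\kk=\oo_\chi[1/p]$.

We may specialize $\sing^{-1}$ and $\omega_\nn$ at $\chi$. For each $x\in V_\chi^\nn$ this gives a class $z_x\in\HH_\nn(\kk)$ with $\loc_vz_x=0$ and $\sing z_x=x$. By Lemma~\ref{lem:inj}, it is the only class with these two properties. The specialized form $\omega$ satisfies
\begin{equation}\label{eq:omega}
\omega(x,y)=b(\fin z_x,y)\qquad(y\in V_\chi^\nn).
\end{equation}

Put $U=\kk u_0\oplus V_\chi^\nn$. Extend $x\mapsto z_x$ linearly by $z_{u_0}=\kappa_{\emptyset,\chi}$, and extend $\omega$ to the alternating form on $U$ for which \eqref{eq:omega} still holds. Since $\nn$ is generic, $\omega(u_0,U_\fl)\neq0$ for each $\fl$.

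For $I\subset\nn$, Lemma~\ref{lem:local}(ii) and the uniqueness above show that $\kappa_{I,\chi}=z_{u_I}$, where
$$u_I=\frac{\chi(\delta_I)}{\chi(\delta_\emptyset)}\,u_0+\sing\kappa_{I,\chi}.$$
Let $\fl\in I$ and $y\in U_\fl$. Lemma~\ref{lem:local}(i) gives $\omega(u_I,y)=0$ and
$$\langle(u_I)_\fl,y\rangle=\langle\tau\fin_\fl\kappa_{I\setminus\fl,\chi},y\rangle=-b(\fin_\fl\kappa_{I\setminus\fl,\chi},y)=-\omega(u_{I\setminus\fl},y).$$
These are the relations \eqref{eq:relations}. By Lemma~\ref{lem:pf}, $\chi(\delta_\nn)=\chi(\Pf(\omega_\nn))\,\chi(\delta_\emptyset)$. This holds for all but finitely many $\chi$ of finite order, so the identity holds in $Q$.
\end{proof}

\subsection{The existence of core vertices}
\subsubsection{Controlling the residual cohomology}
Apply Proposition~\ref{prop:cheb}(i) repeatedly with $\kk=\FF_p$. We obtain a generic vertex $\nn_0$ such that the maps $\fin_\fl$, for $\fl\in\nn_0$, are jointly injective on the finite group $H^1(G_{K,1},E[p])$.

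\begin{lemma}\label{lem:n0}
Let $\nn\supset\nn_0$. Then $\partial:\TT^\nn\to X$ is surjective, and $(\sing,\fin)$ is injective on $\HH_\nn(B)$ for every quotient ring $B$ of $\LL$.
\end{lemma}
\begin{proof}
Let $M$ be a finite quotient of $\TT$ or a finite submodule of $\TT^*$, cut out by an ideal of $\LL$. Then $M[\mm]$ is a sum of copies of $E[p]$. So $\fin$ is injective on $H^1(G_{K,1},M)[\mm]=H^1(G_{K,1},M[\mm])$, and hence on all of $H^1(G_{K,1},M)$. For submodules of $\TT^*$, this says that the dual of $\partial$ is injective. For quotients of $\TT$, it gives the second assertion, since the kernel of $\sing$ is $H^1(G_{K,1},T_B)$.
\end{proof}

Fix a height one prime $\fP$. Put $A=\LL_\fP$, and let $\kk$ be its residue field. From now on, all vertices are generic and contain $\nn_0$.

The $A$-module $W_\nn\otimes A$ is free of rank $2|\nn|$. By Lemma~\ref{lem:image}(iii), the module $H^1(K_v,\TT)$ has no $\fP$-torsion, so $W_\nn\otimes A$ is saturated in $\HH_\nn(\LL)\otimes A$. Together with Lemma~\ref{lem:basic}(ii), this gives an inclusion
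$$\overline W_\nn:=W_\nn\otimes\kk\subset\HH_\nn(\kk).$$

Equip $T_A^\nn\oplus T_A^\nn$ with the split quadratic form $(x,y)\mapsto b(x,y)$. By Proposition~\ref{prop:duality}(ii) and Lemma~\ref{lem:n0}, the map $(\sing,\fin)$ identifies $W_\nn\otimes A$ with a Lagrangian, that is, an isotropic direct summand of half the rank.

\begin{define}
Put $Z_\nn=\ker(\fin:\overline W_\nn\to T_\kk^\nn)$. We call $\nn$ a \emph{core vertex at $\fP$} if $Z_\nn=0$.
\end{define}

\begin{lemma}\label{lem:even}
The dimension of $Z_\nn$ is even.
\end{lemma}
\begin{proof}
For two Lagrangians in a split quadratic space over $A$, the dimension of their intersection has the same parity over $\kk$ and over $Q$. This is because the parity only records whether they lie on the same component of the orthogonal Grassmannian. Apply this to $W_\nn\otimes A$ and $T_A^\nn\oplus0$. Over $\kk$ the intersection is $Z_\nn$. Over $Q$ it is the radical of the alternating form $\omega_\nn$, which has even dimension.
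\end{proof}

\subsubsection{Lowering the Selmer rank}
\begin{prop}\label{prop:core}
There is a core vertex at $\fP$.
\end{prop}
\begin{proof}
We first describe the effect of adding one ultraprime. Let $\nn'=\nn\cup\{\fl\}$. Since $\partial$ is already surjective on $\TT^\nn$, the map $\sing_\fl:W_{\nn'}\to\TT$ is surjective. Counting dimensions, we see that its kernel on $\overline W_{\nn'}$ is $\overline W_\nn$.

Let $Z'\subset\overline W_{\nn'}$ be the common kernel of the $\fin_{\fl'}$ for $\fl'\in\nn$. Then
$$Z_\nn=\ker(\sing_\fl|_{Z'}),\qquad Z_{\nn'}=\ker(\fin_\fl|_{Z'}).$$
Let $\Pi\subset T_\kk\oplus T_\kk$ be the image of $Z'$ under $(\sing_\fl,\fin_\fl)$. It is the reduction of the Lagrangian $\overline W_{\nn'}$ along the isotropic subspace $T_\kk^\nn\oplus0$, so it is an isotropic plane.

Now suppose that $Z_\nn\neq0$. By Lemma~\ref{lem:even}, its dimension is at least two.

\emph{Case 1: $Z_\nn$ is not pure.} By Proposition~\ref{prop:cheb}, we may choose a generic $\fl$ with $\fin_\fl(Z_\nn)=T_\kk$. Then $\Pi=0\oplus T_\kk$ and $Z'=Z_\nn$. Hence $\dim Z_{\nn'}=\dim Z_\nn-2$.

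\emph{Case 2: $Z_\nn$ is pure.} Then $\fP=(\gamma-1)$, $T_\kk=V$, and $Z_\nn$ lies in the $\varepsilon$-eigenspace of $\tau$ for some sign $\varepsilon$. Choose a generic $\fl$ with $\fin_\fl(Z_\nn)\neq0$. By \eqref{eq:conj}, $\fin_\fl(Z_\nn)$ is the eigenline $V^\varepsilon$. Thus $\Pi\cap(0\oplus V)=0\oplus V^\varepsilon$.

The line $V^\varepsilon$ is its own orthogonal complement for $b$. Take $(x,y)\in\Pi$ with $x\ne0$. Orthogonality to $0\oplus V^\varepsilon$ gives $x\in V^\varepsilon$, and then $b(x,y)=0$ gives $y\in V^\varepsilon$. So $\Pi=V^\varepsilon\oplus V^\varepsilon$.

It follows that $\dim Z_{\nn'}=\dim Z_\nn$, and that $Z_{\nn'}$ contains a class $z$ with $0\neq\sing_\fl z\in V^\varepsilon$. By \eqref{eq:conj}, this $z$ is not in the $\varepsilon$-eigenspace. On the other hand, $Z_{\nn'}\cap Z_\nn$ is non-zero and does lie in that eigenspace. So $Z_{\nn'}$ is not pure, and Case~1 applies to $\nn'$.

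In either case, adding at most two ultraprimes lowers the dimension by two. Starting from $\nn_0$, we reach a core vertex in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\nn$ be a core vertex at $\fP$. The map $\fin:W_\nn\otimes A\to T_A^\nn$ is a map between free modules of the same rank that is injective modulo $\fP$. So it is an isomorphism. By Proposition~\ref{prop:duality}(i) and Lemma~\ref{lem:n0}, the map $\sing:W_\nn\otimes A\to T_A^\nn$ is injective with cokernel $X_\fP$. Since $b$ is perfect,
$$2\ord_\fP\Pf(\omega_\nn)=\ord_\fP\det(\fin\circ\sing^{-1})=-\length X_\fP.\qedhere$$
\end{proof}

{\small
\begin{thebibliography}{CLW26}

\bibitem[BDP13]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna. Generalized Heegner cycles and $p$-adic Rankin $L$-series. \emph{Duke Math. J.} 162, 2013.

\bibitem[Bra11]{Bra} M.~Brako\v{c}evi\'c. Anticyclotomic $p$-adic $L$-function of central critical Rankin--Selberg $L$-value. \emph{IMRN}, 2011.

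\bibitem[BCGS]{BCGS} A.~Burungale, F.~Castella, G.~Grossi and C.~Skinner. Non-vanishing of Kolyvagin systems and Iwasawa theory. \emph{Camb. J. Math.}; arXiv:2312.09301.

\bibitem[BCS25]{BCS} A.~Burungale, F.~Castella and C.~Skinner. Base change and Iwasawa main conjectures for $\mathrm{GL}_2$. \emph{IMRN}, 2025.

\bibitem[BT26]{BT} A.~Burungale and Y.~Tian. Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI. arXiv:2612.09147.

\bibitem[B\"uy16]{Buy} K.~B\"uy\"ukboduk. Deformations of Kolyvagin systems. \emph{Ann. Math. Qu\'ebec} 40, 2016.

\bibitem[Cas18]{Cas} F.~Castella. On the $p$-part of the Birch--Swinnerton-Dyer formula for multiplicative primes. \emph{Camb. J. Math.} 6, 2018, and erratum.

\bibitem[CGS25]{CGS} F.~Castella, G.~Grossi and C.~Skinner. Mazur's main conjecture at Eisenstein primes. \emph{Math. Ann.}, 2025. Numbering as in arXiv:2303.04373.

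\bibitem[CH18]{CH} F.~Castella and M.-L.~Hsieh. Heegner cycles and $p$-adic $L$-functions. \emph{Math. Ann.} 370, 2018.

\bibitem[CLW22]{CLW} F.~Castella, Z.~Liu and X.~Wan. Iwasawa--Greenberg main conjecture for nonordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$. \emph{Forum Math. Sigma} 10, 2022, and the authors' addendum.

\bibitem[CLW26]{CLW2} F.~Castella, Z.~Liu and X.~Wan. Kato's main conjecture for nonordinary modular forms. arXiv:2608.29470.

\bibitem[CS26]{CS} F.~Castella and T.~Sano. On refined nonvanishing conjectures by Kurihara and Kolyvagin. arXiv:2601.14504.

\bibitem[Dia91]{Dia} F.~Diamond. Congruence primes for cusp forms of weight $k\geq2$. \emph{Ast\'erisque} 196--197, 1991.

\bibitem[FW21]{FW} O.~Fouquet and X.~Wan. The Iwasawa Main Conjecture for universal families of modular motives. Preprint, arXiv:2107.13726.

\bibitem[GV00]{GV} R.~Greenberg and V.~Vatsal. On the Iwasawa invariants of elliptic curves. \emph{Invent. Math.} 142, 2000.

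\bibitem[Gro91]{Gro} B.~Gross. Kolyvagin's work on modular elliptic curves. In \emph{$L$-functions and arithmetic}, LMS Lecture Note Ser. 153, 1991.

\bibitem[Hid88]{Hid} H.~Hida. A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms II. \emph{Ann. Inst. Fourier} 38, 1988.

\bibitem[How04]{How} B.~Howard. The Heegner point Kolyvagin system. \emph{Compos. Math.} 140, 2004.

\bibitem[Hsi14]{Hsi} M.-L.~Hsieh. Special values of anticyclotomic Rankin--Selberg $L$-functions. \emph{Doc. Math.} 19, 2014.

\bibitem[Kat81]{Kat} N.~Katz. Serre--Tate local moduli. In \emph{Surfaces alg\'ebriques}, Lecture Notes in Math. 868, 1981.

\bibitem[Kim26]{Kim} C.-H.~Kim. On the arithmetic of Tate--Shafarevich groups via Kolyvagin's conjecture. arXiv:2609.15328.

\bibitem[Kol91]{Kol} V.~Kolyvagin. On the structure of Selmer groups. \emph{Math. Ann.} 291, 1991.

\bibitem[KL19]{KL} D.~Kriz and C.~Li. Goldfeld's conjecture and congruences between Heegner points. \emph{Forum Math. Sigma} 7, 2019.

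\bibitem[LMX23]{LMX} A.~Lei, K.~M\"uller and J.~Xia. On the Iwasawa invariants of BDP Selmer groups and BDP $p$-adic $L$-functions. arXiv:2302.06553.

\bibitem[LN26]{LN} A.~Lei and P.~Neamti. Anticyclotomic Iwasawa theory at potentially ordinary primes. arXiv:2611.03195.

\bibitem[LZ26]{LZ} A.~Lei and L.~Zhao. Kolyvagin's conjecture at non-ordinary primes. arXiv:2609.13088.

\bibitem[LZZ18]{LZZ} Y.~Liu, S.~Zhang and W.~Zhang. A $p$-adic Waldspurger formula. \emph{Duke Math. J.} 167, 2018.

\bibitem[MR04]{MR} B.~Mazur and K.~Rubin. Kolyvagin systems. \emph{Mem. Amer. Math. Soc.} 168(799), 2004.

\bibitem[OA26]{OA} OpenAI. The Selmer converse for elliptic curves at every prime. Preprint, 2026, github.com/openai/math.

\bibitem[Rib84]{Rib} K.~Ribet. Congruence relations between modular forms. In \emph{Proceedings of the ICM (Warsaw, 1983)}, 1984.

\bibitem[SZ14]{SZ} C.~Skinner and W.~Zhang. Indivisibility of Heegner points in the multiplicative case. arXiv:1407.1099.

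\bibitem[Swe20]{Swe} N.~Sweeting. Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory. arXiv:2012.11771.

\bibitem[Wan16]{Wan} X.~Wan. Iwasawa main conjecture for non-ordinary modular forms. arXiv:1607.07729; incorporated into \cite{FW}.

\bibitem[Xu26]{Xu} R.~Xu. Zeta elements for $p$-ordinary modular forms over imaginary quadratic fields and applications. arXiv:2609.38558.

\bibitem[Zha14]{Zha} W.~Zhang. Selmer groups and the indivisibility of Heegner points. \emph{Camb. J. Math.} 2, 2014.

\end{thebibliography}
}
\end{document}
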